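\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Mixing Foia\c{s}--Str\u{a}til\u{a} measures]{Mixing measures with the Foia\c{s}--Str\u{a}til\u{a} property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Foia\c{s} and Str\u{a}til\u{a} proved that an ergodic stationary process is Gaussian when its spectral measure is non--atomic and lives on a symmetrized Kronecker set. We show that there are mixing (Rajchman) measures with the same property. Indeed, Salem sets of every dimension in $(0,1/2)$ can replace Kronecker sets, while no Salem set of dimension greater than $1/2$ can. We also obtain a mixing automorphism that is determined up to isomorphism by its spectrum, and a mixing masa that is determined by its measure--multiplicity invariant among the masas arising from ergodic $\Z$--actions.
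\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the extent to which the spectrum of a dynamical system controls the system. An ergodic automorphism with discrete spectrum is determined by its spectrum, by the theorem of Halmos and von Neumann. For continuous spectrum this usually fails, and the known positive results rest on the following notion. We write $\T=\mathbb{R}/\Z$.

\begin{Definition}
A finite symmetric non--atomic measure $\sigma$ on $\T$ is an \emph{FS measure} if the process $(f\circ T^{n})_{n\in\Z}$ is Gaussian whenever $T$ is an ergodic automorphism and $f$ is a real $L^{2}$ function with spectral measure $\sigma$. A compact symmetric set $K\subset\T$ is an \emph{FS set} if every finite symmetric non--atomic measure carried by $K$ is an FS measure.
\end{Definition}

Recall that a compact set is a Kronecker set if every continuous unimodular function on it is a uniform limit of characters.

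\begin{Theorem}[\cite{FS}]\label{classical}
If $K^{+}\subset\T$ is a Kronecker set, then $K^{+}\cup(-K^{+})$ is an FS set.
\end{Theorem}

The class of FS measures was studied by Lema\'nczyk and Parreau \cite{LP} and by Lema\'nczyk, Parreau and Thouvenot \cite{LPT}. The strongest results known to us are due to Parreau \cite{Par}. He extended Theorem \ref{classical} to independent Helson sets, and he dispensed with the Helson condition for functions whose moments satisfy Carleman's condition. A measure is called \emph{mixing}, or Rajchman, if its Fourier coefficients tend to zero. A Helson set carries no nonzero mixing measure \cite{Hel}, so these results do not produce a mixing FS measure. To the best of our knowledge, the existence of such a measure has remained open, as has the existence of a mixing automorphism determined by its spectrum (see \cite{LPT,Par} and the survey \cite{KL} for background). We settle both questions.

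\begin{Theorem}\label{mainA}
$(i)$ For every $\alpha\in(0,1/2)$ there is an FS set of Hausdorff dimension $\alpha$ that carries a symmetric probability measure $\sigma$ with
\[
\widehat{\sigma}(n)=O\big(\abs{n}^{-\alpha/2}\log\abs{n}\big)\quad\text{as }\abs{n}\to\infty.
\]
$(ii)$ No FS set carries a probability measure whose Fourier coefficients are in $\ell^{4}(\Z)$.
\end{Theorem}

\begin{Theorem}\label{mainB}
There is a mixing automorphism $T$ such that every automorphism spectrally isomorphic to $T$ is isomorphic to $T$.
\end{Theorem}

Thus $1/4$ is the critical exponent of Fourier decay on FS sets. The measures in Theorem \ref{mainA} vanish on all independent Borel sets (Remark \ref{notindep}), so algebraic independence, on which Theorem \ref{classical} and Parreau's results depend, is not needed.

Our proof of Theorem \ref{mainA}$(ii)$ shares a technique with the work of Cameron, Fang and Mukherjee \cite{CFM} on mixing masas. They disintegrate a measure on a square, compute the Fourier coefficients of its fibres, and use Wiener's theorem to tell atomic fibres from diffuse ones. For crossed products their measure is the maximal spectral type in sheared coordinates, and in this way they exclude certain Koopman spectra for algebraic actions. A similar dichotomy appears here for the addition map $K\times K\to\T$. The fibre over $0$ accounts for the covariance of a process with spectrum in $K$. If the other fibres are uniformly finite and $K$ is sufficiently random, then we show that nothing else contributes to the law of the process. If $K$ carries a measure with coefficients in $\ell^{4}$, then Wiener's theorem gives diffuse fibres, and these produce non--Gaussian processes.

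The paper is organized as follows. Section 2 fixes notation. Section 3 contains the main new ingredient, a central limit theorem for trigonometric polynomials that holds uniformly over all choices of small coefficients (Theorem \ref{clt}). It uses no moments beyond the second. Its proof combines random thinning, in the spirit of Maurey's empirical method \cite{Pi}, with a form of Stein's differential equation for characteristic functions. Sorting coefficients by size, and playing the entropy of sparse polynomials against the randomness of their frequencies, are ideas from Bourgain's work on $\Lambda(p)$ sets \cite{Bo}.

In Section 4 we pass from polynomials to ergodic processes and prove Theorem \ref{mainA}. The sets are random Cantor sets of the kind that goes back to Salem \cite{Sa} and Rudin \cite{Ru}. In Section 5 we prove Theorem \ref{mainB} and exhibit singular mixing measures of full support that are not maximal spectral types. Section 6 gives the application to masas. The probabilistic lemma behind the constructions is proved in the appendix.

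\section{Preliminaries and Setup}

Write $e(t)=e^{2\pi it}$, let $\lambda$ be Haar measure on $\T$, and let $\abs{t}$ be the distance from $t\in\T$ to $0$. For a finite measure $\nu$ put $\widehat{\nu}(n)=\int e(nt)\,d\nu(t)$. Wiener's theorem states that
\begin{equation}\label{wiener}
\lim_{N\to\infty}\frac{1}{2N+1}\sum_{\abs{n}\leq N}\abs{\widehat{\nu}(n)}^{2}=\sum_{t\in\T}\nu(\{t\})^{2}.
\end{equation}
A set $K^{+}\subset\T$ is \emph{independent} if it is a free basis of the subgroup it generates.

An automorphism is an invertible measure preserving transformation $T$ of a standard probability space $(X,\mu)$. Put $Uf=f\circ T$. The spectral measure $\sigma_{f}$ of $f\in L^{2}(\mu)$ is defined by $\widehat{\sigma_{f}}(n)=\langle U^{n}f,f\rangle$. We write $\sigma_{T}$ for a symmetric probability measure representing the maximal spectral type of $U$ on $L^{2}(\mu)\ominus\mathbb{C}1$. If $f$ is real, its spectral projections on $B$ and on $-B$ are complex conjugates.

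For a symmetric non--atomic measure $\sigma\neq0$, let $G_{\sigma}$ be the shift on the centered stationary Gaussian process with covariance $\widehat{\sigma}$. We use the following classical facts \cite[Chapter 14]{CFS}.

\begin{Theorem}\label{gauss}
The automorphism $G_{\sigma}$ is weakly mixing, and its maximal spectral type is that of $\sum_{k\geq1}\sigma^{*k}/k!$. It is mixing if $\sigma$ is mixing. It has simple spectrum if $\sigma$ is carried by $K^{+}\cup(-K^{+})$ with $K^{+}$ compact and independent.
\end{Theorem}

Time averages will be taken with Fej\'er weights. For an integer $L\geq2$, let
\[
w_{L}(k)=\frac{1}{L}\Big(\frac{\sin(\pi k/L)}{\pi k/L}\Big)^{2},\qquad k\in\Z,
\]
with $w_{L}(0)=1/L$. These are the Fourier coefficients of a triangle function:
\begin{equation}\label{fejer}
\sum_{k\in\Z}w_{L}(k)e(kt)=\max(1-L\abs{t},0),\qquad t\in\T.
\end{equation}
In particular, $w_{L}$ is a probability on $\Z$. For a function $\psi$ on $\Z$, we write $\M\psi$ for its mean and $\norm{\psi}$ for its $L^{2}$--norm with respect to $w_{L}$. For $a\in\T$, put $e_{a}(k)=e(ak)$ and $\widehat{\psi}(a)=\M(\psi e_{-a})$. By \eqref{fejer}, $e_{a}$ and $e_{b}$ are orthogonal when $\abs{a-b}\geq1/L$.

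\begin{Lemma}\label{bessel}
Let $(y_{j})$ be a finite family in $\T$ having at most $g$ terms in each open arc of length $2/L$. Then, for all $\psi\in L^{2}(w_{L})$ and all scalars $z_{j}$,
\[
\sum_{j}|\widehat{\psi}(y_{j})|^{2}\leq g\norm{\psi}^{2},\qquad
\Big\Vert\sum_{j}z_{j}e_{y_{j}}\Big\Vert^{2}\leq g\sum_{j}\abs{z_{j}}^{2}.
\]
\end{Lemma}

\begin{proof}
By \eqref{fejer}, the Gram matrix of $(e_{y_{j}})$ is symmetric, with nonnegative entries and row sums at most $g$. So its norm is at most $g$.
\end{proof}

\section{Scattered Sets and a Central Limit Theorem}

In this section $\Lambda\subset(0,1/2)$ is finite and $\Gamma=\Lambda\cup(-\Lambda)\subset\T$. Call $c\in\ell^{2}(\Gamma)$ \emph{Hermitian} if $c_{-a}=\overline{c_{a}}$ for all $a$. In that case $P_{c}=\sum_{a\in\Gamma}c_{a}e_{a}$ is real valued. We write $\norm{c}$ for the $\ell^{2}$--norm, and $\F\psi=(\widehat{\psi}(a))_{a\in\Gamma}$.

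\begin{Definition}\label{scattered}
Let $g\geq1$. The set $\Gamma$ is \emph{$g$--scattered at scale $L$} if the following hold.
\begin{itemize}
\item[(S1)] Distinct points of $\Gamma\cup\{0\}$ are at distance at least $1/L$.
\item[(S2)] Each open arc of length $2/L$ contains $a+b$ for at most $g$ pairs $(a,b)\in\Gamma\times\Gamma$ with $a+b\neq0$.
\item[(S3)] For every integer $m\geq1$ and every Hermitian $c$ with $\abs{\supp c}\leq m$ and $\norm{c}\leq m$, there is $E\subset\Gamma$ with $\abs{E}\leq gm$ and
$\norm{1_{\Gamma\setminus E}\F e^{iP_{c}}}^{2}\leq m^{-1/g}$.
\end{itemize}
\end{Definition}

Under (S1), $\F$ is a contraction into $\ell^{2}(\Gamma)$, $\F1=0$, and $\norm{P_{c}}=\norm{c}$. The exceptional set in (S3) is larger than the support of $c$. The next lemma makes it an arbitrarily small fraction of that support, once a linear term is subtracted.

\begin{Lemma}\label{linear}
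Let $g,V\geq1$ and $0<\theta<1$. There is $C=C(g,V,\theta)$ with the following property. Let $\Gamma$ be $g$--scattered at some scale, let $s\geq1$, and let $c$ be Hermitian with $\abs{\supp c}\leq s$ and $\norm{c}\leq V$. Put $\psi=e^{iP_{c}}$. Then there is $E\subset\Gamma$ with $\abs{E}\leq\theta s$ and
\[
\norm{1_{\Gamma\setminus E}\big(\F\psi-i(\M\psi)c\big)}\leq Cs^{-1/(2g)}.
\]
\end{Lemma}

\begin{proof}
All constants in this proof depend only on $g,V,\theta$. Put
\[
p=\frac{\theta}{5(g+1)},\qquad \kappa=\frac{V}{\sqrt{ps}}.
\]
For bounded $s$ we may take $E=\emptyset$. So assume that $ps\geq1$, $2\kappa\leq p$ and $V/p\leq4ps$.

Let $H=\{a:\abs{c_{a}}>\kappa\}$, so that $\abs{H}\leq ps$. Let $Z=\supp c\setminus H$ and $Z^{+}=Z\cap\Lambda$. For $a\in Z$ put $X_{a}=c_{a}e_{a}+\overline{c_{a}}e_{-a}$. Then $X_{-a}=X_{a}$ and $\abs{X_{a}}\leq2\abs{c_{a}}\leq2\kappa$. Take independent variables $\xi_{b}$, $b\in Z^{+}$, equal to $1$ with probability $p$ and to $0$ otherwise. Set $\xi_{-b}=\xi_{b}$, and $\xi_{a}=0$ for $a\notin Z$. Define
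\[
B=\{a:\xi_{a}=1\},\qquad c^{\xi}=1_{H}c+p^{-1}1_{B}c,\qquad \psi_{\xi}=e^{iP_{c^{\xi}}},\qquad Y=\F\psi_{\xi}.
\]
We compute the mean of $Y$, show that $Y$ is concentrated outside $B$, and apply (S3) to one value of $\xi$.

\emph{The mean of $\psi_{\xi}$.} Let $u(x)=1-p+pe^{ix/p}$. For real $x$ with $\abs{x}\leq p$,
\begin{equation}\label{taylor}
u(x)=\exp\Big(ix-\frac{1-p}{2p}x^{2}+O(\abs{x}^{3})\Big),\qquad \frac{1}{u(x)}=1-ix+O(x^{2}).
\end{equation}
Put $\varphi=\E\psi_{\xi}=\exp(iP_{1_{H}c})\prod_{b\in Z^{+}}u(X_{b})$. We have $\sum_{b\in Z^{+}}\abs{X_{b}}^{3}=O(\kappa)$ pointwise, and
\[
\sum_{b\in Z^{+}}X_{b}^{2}=\norm{1_{Z}c}^{2}+\sum_{a\in Z}c_{a}^{2}e_{2a}.
\]
By (S2) and Lemma \ref{bessel}, the last sum has norm at most $\sqrt{g}\,\kappa V$. Hence \eqref{taylor} gives
\begin{equation}\label{mean}
\norm{\varphi-\rho\psi}=O(\kappa),\qquad
\rho:=\exp\Big(-\frac{1-p}{2p}\norm{1_{Z}c}^{2}\Big)\geq e^{-V^{2}/(2p)}.
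\end{equation}

\emph{Conditional means.} Define $\overline{Y}\in\ell^{2}(\Gamma)$ by $\overline{Y}_{a}=\E(Y_{a}\mid\xi_{a}=0)$. If $a\notin Z$, then $\overline{Y}_{a}=\widehat{\varphi}(a)$. If $a\in Z$, then $\E(\psi_{\xi}\mid\xi_{a}=0)=\varphi/u(X_{a})$. Since $\abs{\varphi}\leq1$, \eqref{taylor} gives
\[
\overline{Y}_{a}=\widehat{\varphi}(a)-ic_{a}\M\varphi-i\overline{c_{a}}\,\widehat{\varphi}(2a)+O(\abs{c_{a}}^{2}).
\]
As vectors indexed by $Z$, the last two terms have norm $O(\kappa)$; for the first of them we use (S2) and Lemma \ref{bessel}. Together with \eqref{mean}, this yields
\begin{equation}\label{condmean}
\norm{\overline{Y}-\rho\big(\F\psi-i(\M\psi)1_{Z}c\big)}=O(\kappa).
\end{equation}

\emph{Concentration.} For $b\in Z^{+}$, let $\partial_{b}$ denote the increment caused by replacing $\xi_{b}$ with $1-\xi_{b}$. Then
\[
\partial_{b}\psi_{\xi}=\pm ip^{-1}X_{b}\psi_{\xi}+r_{b},\qquad \abs{r_{b}}\leq2p^{-2}\abs{c_{b}}^{2},
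\]
and therefore
\[
\abs{\partial_{b}Y_{a}}\leq p^{-1}\kappa\big(|\widehat{\psi_{\xi}}(a-b)|+|\widehat{\psi_{\xi}}(a+b)|\big)+\abs{\widehat{r_{b}}(a)}.
\]
Square this and sum over $b\in Z^{+}$ and $a\in\Gamma\setminus\{b,-b\}$. The pairs $(a,b)$ and $(a,-b)$ that occur are distinct and have nonzero sums. By (S2) and Lemma \ref{bessel}, the first term contributes $O(\kappa^{2})$. The second contributes $O(\sum_{b}\norm{r_{b}}^{2})=O(\kappa^{2})$. Thus, for every $\xi$,
\[
\sum_{b\in Z^{+}}\sum_{a\neq\pm b}\abs{\partial_{b}Y_{a}}^{2}=O(\kappa^{2}).
\]
The Efron--Stein inequality \cite[Theorem 3.1]{BLM} bounds the variance of a function $W$ of independent $\{0,1\}$--valued variables by $\sum_{b}\E\abs{\partial_{b}W}^{2}$. Apply it to $Y_{a}$ conditionally on $\xi_{a}=0$, multiply by $\Prob(\xi_{a}=0)$, and sum over $a$. We get
\[
\E\norm{1_{\Gamma\setminus B}(Y-\overline{Y})}^{2}\leq\sum_{b\in Z^{+}}\sum_{a\neq\pm b}\E\abs{\partial_{b}Y_{a}}^{2}=O(\kappa^{2}).
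\]
Also $\E\abs{B}\leq ps$. By Markov's inequality, we can fix $\xi$ such that
\begin{equation}\label{choice}
\abs{B}\leq3ps,\qquad \norm{1_{\Gamma\setminus B}(Y-\overline{Y})}=O(\kappa).
\end{equation}

\emph{Conclusion.} Let $m=\lceil4ps\rceil\leq5ps$. Then $\abs{\supp c^{\xi}}\leq m$ and $\norm{c^{\xi}}\leq V/p\leq m$. By (S3), there is $E_{0}$ with $\abs{E_{0}}\leq gm$ and $\norm{1_{\Gamma\setminus E_{0}}Y}\leq m^{-1/(2g)}$. Put $E=E_{0}\cup B\cup H$, so that $\abs{E}\leq(g+1)m\leq\theta s$. Outside $E$ we have $1_{Z}c=c$. So \eqref{condmean} and \eqref{choice} give
\[
\rho\norm{1_{\Gamma\setminus E}\big(\F\psi-i(\M\psi)c\big)}\leq m^{-1/(2g)}+O(\kappa)=O(s^{-1/(2g)}).
\]
Now use the lower bound for $\rho$ in \eqref{mean}.
\end{proof}

\begin{Theorem}\label{clt}
Let $g,V\geq1$ and $\varepsilon>0$. There is $\delta>0$ such that
\[
\abs{\M e^{iP_{c}}-e^{-\norm{c}^{2}/2}}\leq\varepsilon
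\]
whenever $\Gamma$ is $g$--scattered at some scale and $c$ is Hermitian with $\norm{c}\leq V$ and $\norm{c}_{\infty}\leq\delta$.
\end{Theorem}

\begin{proof}
For Hermitian $u$ with $\norm{u}\leq V$, put
\[
\Psi_{u}=\exp\big(iP_{u}+\norm{u}^{2}/2\big),\qquad \D(u)=\F\Psi_{u}-i(\M\Psi_{u})u\in\ell^{2}(\Gamma).
\]
Then $\D(0)=0$. The maps $u\mapsto\Psi_{u}$ and $u\mapsto\D(u)$ are Lipschitz, with a constant $C_{1}$ depending only on $V$. It suffices to show that $\abs{\M\Psi_{c}-1}\leq\varepsilon$.

Enumerate $\Lambda$ as $a_{1},a_{2},\ldots$ so that $\abs{c_{a_{j}}}$ is nonincreasing. Let $I_{0}=\{\pm a_{1}\}$ and $I_{r}=\{\pm a_{j}:2^{r-1}<j\leq2^{r}\}$ for $r\geq1$. Put $c^{r}=1_{I_{r}}c$, $c^{>r}=\sum_{q>r}c^{q}$ and $\omega_{r}=\norm{c^{r}}$. If $r\geq2$ and $I_{r}\neq\emptyset$, then $I_{r-1}$ has $2^{r-1}$ points. Hence
\begin{equation}\label{sorted}
\abs{c_{a}}^{2}\leq2^{1-r}\omega_{r-1}^{2}\qquad(a\in I_{q},\ q\geq r\geq2).
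\end{equation}

Fix $\theta\in(0,1)$ and $r_{0}\geq2$, to be chosen later. For $r\geq r_{0}$ and $0\leq t\leq1$, let
\[
u(r,t)=\sum_{r_{0}\leq q<r}c^{q}+tc^{r}.
\]
These segments form a path from $0$ to $c^{*}=c^{>r_{0}-1}$. Since $c^{r}$ is Hermitian, $\M(P_{c^{r}}\Psi)=\langle\F\Psi,c^{r}\rangle$ for all $\Psi$. Also $\langle u(r,t),c^{r}\rangle=t\omega_{r}^{2}$. Therefore
\[
\frac{d}{dt}\M\Psi_{u(r,t)}=\M\big((iP_{c^{r}}+t\omega_{r}^{2})\Psi_{u(r,t)}\big)=i\langle\D(u(r,t)),c^{r}\rangle.
\]
Put $\Delta_{r,t}=\D(u(r,t))-\D(u(r,0))$, so that $\D(u(r,t))=\sum_{r_{0}\leq q<r}\Delta_{q,1}+\Delta_{r,t}$. Integrating along the path and interchanging two finite sums, we obtain
\begin{equation}\label{telescope}
\M\Psi_{c^{*}}-1=i\sum_{r\geq r_{0}}\Big(\langle\Delta_{r,1},c^{>r}\rangle+\int_{0}^{1}\langle\Delta_{r,t},c^{r}\rangle\,dt\Big).
\end{equation}

We have $\norm{\Delta_{r,t}}\leq C_{1}\omega_{r}$. The vectors $u(r,t)$ and $u(r,0)$ have supports of size at most $2^{r+1}$. Applying Lemma \ref{linear} to both, we find a set $E$ with $\abs{E}\leq\theta2^{r+2}$ and
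\[
\norm{1_{\Gamma\setminus E}\Delta_{r,t}}\leq C_{2}2^{-r/(2g)},\qquad C_{2}=C_{2}(g,V,\theta).
\]
Let $v$ be either $c^{r}$ or $c^{>r}$. By \eqref{sorted}, $\norm{1_{E}v}\leq\sqrt{8\theta}\,\omega_{r-1}$, and so
\[
\abs{\langle\Delta_{r,t},v\rangle}\leq C_{1}\sqrt{8\theta}\,\omega_{r}\omega_{r-1}+C_{2}V2^{-r/(2g)}.
\]
Insert this in \eqref{telescope}. Since $\sum_{r}\omega_{r}\omega_{r-1}\leq V^{2}$ and $\norm{c-c^{*}}\leq2^{r_{0}/2}\delta$, we get
\[
\abs{\M\Psi_{c}-1}\leq2C_{1}V^{2}\sqrt{8\theta}+2C_{2}V\sum_{r\geq r_{0}}2^{-r/(2g)}+C_{1}2^{r_{0}/2}\delta.
\]
Choose $\theta$, then $r_{0}$, then $\delta$, so that each term is at most $\varepsilon/3$.
\end{proof}

\section{Sets with the Foia\c{s}--Str\u{a}til\u{a} Property}

The uniformity in Theorem \ref{clt} allows the coefficients to depend on a point of an unknown dynamical system. This gives the following criterion.

\begin{Theorem}\label{criterion}
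Let $K^{+}\subset(0,1/2)$ be compact and let $g\geq1$. Suppose there are finite sets $\Lambda_{n}\subset(0,1/2)$, integers $L_{n}\to\infty$ and numbers $h_{n}>0$ with $L_{n}h_{n}\to0$, such that $K^{+}\subset\Lambda_{n}+[-h_{n},h_{n}]$ and $\Gamma_{n}=\Lambda_{n}\cup(-\Lambda_{n})$ is $g$--scattered at scale $L_{n}$. Then $K=K^{+}\cup(-K^{+})$ is an FS set.
\end{Theorem}

\begin{proof}
Let $T$ be an ergodic automorphism of $(X,\mu)$. Let $\mathcal{H}$ be the real vector space of real $f\in L^{2}(\mu)$ whose spectral measure is non--atomic and carried by $K$. This space is invariant under $U^{\pm1}$. So it suffices to show that
\begin{equation}\label{goal}
\int e^{if}d\mu=e^{-\norm{f}_{2}^{2}/2}\qquad(f\in\mathcal{H}).
\end{equation}

We may assume $2h_{n}<1/L_{n}$, so that the arcs $J_{a}=[a-h_{n},a+h_{n}]$, $a\in\Gamma_{n}$, are disjoint. Let $f_{a}$ be the spectral projection of $f$ on $J_{a}$. For almost every $x$, the vector $c^{n}(x)=(f_{a}(x))_{a\in\Gamma_{n}}$ is Hermitian. Put $F_{x}(k)=f(T^{k}x)$. The spectral theorem gives
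\[
\Big\Vert U^{k}f-\sum_{a\in\Gamma_{n}}e(ak)f_{a}\Big\Vert_{2}^{2}\leq\min(4,4\pi^{2}k^{2}h_{n}^{2})\norm{f}_{2}^{2}.
\]
Average over $k$ with the weights $w_{L_{n}}$, and use $w_{L}(k)\leq L/(\pi k)^{2}$ for $k\neq0$. We find
\begin{equation}\label{orbit}
\int_{X}\norm{F_{x}-P_{c^{n}(x)}}^{2}d\mu(x)=O(L_{n}h_{n})\norm{f}_{2}^{2}\longrightarrow0.
\end{equation}

By \eqref{fejer} and ergodicity, the contractions $\sum_{k}w_{L}(k)U^{k}$ converge strongly to the projection on the constants as $L\to\infty$. This holds on $L^{2}(\mu)$, and hence on $L^{1}(\mu)$. Applied to $f^{2}$, it shows that $\norm{F_{x}}\to\norm{f}_{2}$ in measure. By \eqref{orbit} and (S1),
\begin{equation}\label{variance}
\norm{c^{n}(x)}\longrightarrow\norm{f}_{2}\quad\text{in measure}.
\end{equation}

We claim that $\norm{c^{n}(x)}_{\infty}\to0$ in measure. Let $\delta>0$. As $\sigma_{f}$ is non--atomic, the arcs at a sufficiently high level split $K$ into finitely many disjoint symmetric compact sets $K_{j}$ with $\sigma_{f}(K_{j})<\delta^{2}$. The spectral projection $f^{(j)}$ of $f$ on $K_{j}$ belongs to $\mathcal{H}$. Let $c^{n,j}(x)$ be its coefficient vector. For large $n$, each arc $J_{a}$ meets at most one $K_{j}$, so
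\[
\norm{c^{n}(x)}_{\infty}\leq\max_{j}\norm{c^{n,j}(x)}.
\]
By \eqref{variance}, the right side converges in measure to $\max_{j}\Vert f^{(j)}\Vert_{2}<\delta$. This proves the claim.

Theorem \ref{clt}, with $V=\norm{f}_{2}+1$, now shows that $\M\exp(iP_{c^{n}(x)})\to e^{-\norm{f}_{2}^{2}/2}$ in measure. On the other hand, the invariance of $\mu$ and \eqref{orbit} give
\[
\int e^{if}d\mu=\int\M e^{iF_{x}}d\mu(x)=\int\M\exp(iP_{c^{n}(x)})\,d\mu(x)+o(1).
\]
Bounded convergence yields \eqref{goal}.
\end{proof}

We now construct sets to which the criterion applies. Part $(i)$ below is Theorem \ref{mainA}$(i)$.

\begin{Theorem}\label{construction}
There are a compact set $K^{+}\subset[1/8,3/8]$ and a symmetric probability measure $\sigma$ on $K=K^{+}\cup(-K^{+})$ such that $K$ is an FS set and either one of the following, chosen in advance, holds.\\
$(i)$ For a given $\alpha\in(0,1/2)$, the set $K$ has Hausdorff dimension $\alpha$ and $\widehat{\sigma}(m)=O(\abs{m}^{-\alpha/2}\log\abs{m})$.\\
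$(ii)$ The set $K^{+}$ is independent and $\sigma$ is mixing.
\end{Theorem}

\begin{proof}
Start with $K_{0}=[1/8,3/8]$ and $Q_{0}=8$. Suppose that $K_{n-1}$ is a finite union of closed dyadic intervals of length $1/Q_{n-1}$. Let $\ell\leq1/4$ be its length and $\nu_{n-1}$ its normalized Lebesgue measure. Take powers of two $M\geq Q_{n-1}$ and $R$, specified below, and put
\[
Q_{n}=Q=MR,\quad N=\ell M,\quad D=2^{n},\quad L_{n}=Q/D,\quad h_{n}=1/(2Q).
\]
Cut $K_{n-1}$ into $N$ dyadic blocks of length $1/M$. In each block choose one of its $R$ dyadic subintervals of length $1/Q$, uniformly and independently. Let $K_{n}$ be the union of the chosen intervals, and $\Lambda_{n}=\{a_{1},\ldots,a_{N}\}$ the set of their midpoints.

Since $\E\nu_{n}=\nu_{n-1}$, we have for $m\neq0$
\[
\widehat{\nu_{n}}(m)-\widehat{\nu_{n-1}}(m)=\frac{\sin(\pi m/Q)}{\pi m/Q}\,W(m),\qquad W(m)=\frac{1}{N}\sum_{j=1}^{N}\big(e(ma_{j})-\E e(ma_{j})\big).
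\]
Note that $W(m+Q)=-W(m)$. Hoeffding's inequality \cite[Theorem 2.8]{BLM}, applied to real and imaginary parts, gives $\Prob(\abs{W(m)}>\sqrt{2}\,t)\leq4e^{-Nt^{2}/2}$. Take $t^{2}=4N^{-1}\log Q$. With probability at least $1-4/Q$,
\begin{equation}\label{increment}
\abs{\widehat{\nu_{n}}(m)-\widehat{\nu_{n-1}}(m)}\leq3\sqrt{\frac{\log Q}{N}}\,\min\Big(1,\frac{Q}{\abs{m}}\Big)\quad\text{for all }m\neq0.
\end{equation}

In each case we will fix $\eta>0$, independent of $n$, such that
\begin{equation}\label{sparse}
16DN\leq RQ^{-2\eta}
\end{equation}
for all large $M$. By Lemma \ref{random}, $\Lambda_{n}\cup(-\Lambda_{n})$ is then $g(\eta)$--scattered at scale $L_{n}$ with probability at least $3/4$. We fix an outcome for which this and \eqref{increment} both hold. As $L_{n}h_{n}=2^{-n-1}$, Theorem \ref{criterion} applies to $K^{+}=\bigcap_{n}K_{n}$. The bounds below show that $\nu_{n}$ converges weakly to a probability measure $\nu$ on $K^{+}$. We let $\sigma$ be the average of $\nu$ and its reflection.

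$(i)$ Choose $R$ so that $M^{1/\alpha}\leq Q<2M^{1/\alpha}$. Then $\ell Q^{\alpha}/2\leq N\leq Q^{\alpha}$ and $R\geq Q^{1-\alpha}$. So \eqref{sparse} holds for large $M$ with $\eta=(1-2\alpha)/4$. Take $M$ so large that also
\[
3\sqrt{N^{-1}\log Q}\leq2^{-n}Q^{-\alpha/2}\log Q.
\]
For $\abs{m}\geq2$, the right side of \eqref{increment} is then at most $C_{\alpha}2^{-n}\abs{m}^{-\alpha/2}\log\abs{m}$. Summing over $n$ gives the stated decay. It follows that $\sigma$ has finite $s$--energy for $0<s<\alpha$, so $\dim K\geq\alpha$. The reverse inequality holds because $K^{+}$ is covered by at most $Q_{n}^{\alpha}$ intervals of length $1/Q_{n}$.

$(ii)$ Choose $R=M^{n+2}$. Then $N/R\leq Q^{-1/2}$, so \eqref{sparse} holds for large $M$ with $\eta=1/8$. Take $M\geq2n$ so large that $3\sqrt{N^{-1}\log Q}\leq2^{-n}$. Then $\widehat{\nu}$ is a uniform limit of sequences tending to zero, and $\sigma$ is mixing. We require of the outcome, in addition, that
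\begin{equation}\label{norelation}
\Big\vert\sum_{j}q_{j}a_{j}\Big\vert>\frac{n}{Q}\ \text{ in }\T\qquad\text{for all }q\in\Z^{N}\text{ with }0<\sum_{j}\abs{q_{j}}\leq n.
\end{equation}
There are at most $(2N+1)^{n}\leq M^{n}$ such vectors $q$. If $q_{j}\neq0$, then the $R$ possible values of $q_{j}a_{j}$ are $1/Q$--separated in $\T$. Conditioning on the other points, we see that \eqref{norelation} fails with probability at most $M^{n}(2n+1)/R$. This is less than $1/4$ for large $M$, so the requirement can be met.

Suppose that distinct points of $K^{+}$ satisfy a nontrivial integer relation. For large $n$ they lie within $h_{n}$ of distinct points of $\Lambda_{n}$, which contradicts \eqref{norelation}. Thus $K^{+}$ is independent.
\end{proof}

\begin{Remark}\label{notindep}
In case $(i)$ we have $\widehat{\sigma}^{\,k}\in\ell^{2}(\Z)$, and hence $\sigma^{*k}\ll\lambda$, as soon as $k\alpha>1$. If $B$ is compact and $\sigma(B)>0$, then the $k$--fold sum of $B$ has positive Haar measure. So $B$ generates $\T$, which is not a free abelian group. Thus $\sigma$ vanishes on every independent Borel set.
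\end{Remark}

It remains to prove that the range of exponents cannot be enlarged past $1/4$.

\begin{proof}[Proof of Theorem \ref{mainA}$(ii)$]
Let $K$ be compact and symmetric, and let $\nu$ be a probability measure on $K$ with $\widehat{\nu}\in\ell^{4}(\Z)$. The image of $\nu\otimes\nu$ under $(a,b)\mapsto b-a$ has Fourier coefficients $\abs{\widehat{\nu}(n)}^{2}$. So it has a density $u\in L^{2}(\lambda)$. Disintegrating, we get measures $\eta^{y}$ of mass $u(y)$, carried by $K\cap(K-y)$, such that
\[
\iint\phi(a,b-a)\,d\nu(a)\,d\nu(b)=\iint\phi(a,y)\,d\eta^{y}(a)\,d\lambda(y)
\]
for bounded Borel $\phi$. Take $\phi(a,y)=e(ma+ny)$ and apply Parseval's identity in $y$. This gives
\[
\int|\widehat{\eta^{y}}(m)|^{2}d\lambda(y)=\sum_{n\in\Z}\abs{\widehat{\nu}(m-n)}^{2}\abs{\widehat{\nu}(n)}^{2}.
\]
The right side is a convolution of two $\ell^{2}$ sequences, so it tends to $0$ as $\abs{m}\to\infty$. By \eqref{wiener} and Fatou's lemma, $\eta^{y}$ is non--atomic for almost every $y$. Fix an irrational $y$ such that $\eta^{y}$ is non--atomic and nonzero.

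Let $(\zeta_{n})$ be the circularly symmetric complex stationary Gaussian process with spectral measure $\eta^{y}$. Its shift is weakly mixing, so the product of this shift with the rotation $t\mapsto t+y$ is ergodic. On the product consider
\[
f=\operatorname{Re}\big((1+e(t))\zeta_{0}\big).
\]
The functions $\zeta_{0}$ and $e(t)\zeta_{0}$ have spectral measures $\eta^{y}$ and $\eta^{y}*\delta_{y}$, both non--atomic and carried by $K$. Hence $\sigma_{f}$ is non--atomic and carried by $K$. Given $t$, the variable $f$ is centered Gaussian with variance proportional to $\abs{1+e(t)}^{2}$. This variance is not constant, so $\E f^{4}>3(\E f^{2})^{2}$. Thus $f$ is not Gaussian, and $K$ is not an FS set.
\end{proof}

\begin{Remark}
The process just constructed may have spectral measure singular to $\nu$. So Theorem \ref{mainA}$(ii)$ is a statement about sets. We do not know whether an individual FS measure can have Fourier coefficients in $\ell^{4}$, or whether a Salem set of dimension exactly $1/2$ can be an FS set.
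\end{Remark}

\section{Spectra of Mixing Automorphisms}

The passage from the FS property to Gaussian factors and to spectral determination is classical \cite{FS,LPT}. We include the short arguments.

\begin{Lemma}\label{factor}
Let $K$ be as in Theorem \ref{construction}, and let $\sigma'\neq0$ be a symmetric non--atomic measure carried by $K$. If $S$ is ergodic and $\sigma'\ll\sigma_{S}$, then $G_{\sigma'}$ is a factor of $S$.
\end{Lemma}

\begin{proof}
There is an $L^{2}$ function $u$ whose spectral measure is the restriction of $\sigma'$ to $K^{+}$. The real function $f=u+\overline{u}$ has spectral measure $\sigma'$. So $(f\circ S^{n})$ is a Gaussian process with covariance $\widehat{\sigma'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
Let $\sigma$ be as in Theorem \ref{construction}$(ii)$, and put $T=G_{\sigma}$. By Theorem \ref{gauss}, $T$ is mixing and has simple spectrum. Let $S$ be spectrally isomorphic to $T$. Then $S$ is ergodic, has simple spectrum, and $\sigma_{S}\sim\sigma_{T}$. By Lemma \ref{factor}, $T$ is a factor of $S$. The $L^{2}$--space of this factor is a reducing subspace of full maximal spectral type. As the spectrum is simple, it is the whole space. Hence the factor map is an isomorphism.
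\end{proof}

With power decay, a singular component of the spectrum forces an absolutely continuous one.

\begin{Corollary}\label{koopman}
Let $\sigma$ be as in Theorem \ref{construction}$(i)$.\\
$(i)$ If $S$ is ergodic and $\sigma_{S}$ is not singular to $\sigma$, then $S$ has a nontrivial mixing Gaussian factor, and $\sigma_{S}$ is not singular to $\lambda$.\\
$(ii)$ There is a symmetric singular probability measure with support $\T$, and with Fourier coefficients $O(\abs{n}^{-\alpha/2}\log\abs{n})$, whose class is not the maximal spectral type of any ergodic automorphism.
\end{Corollary}

\begin{proof}
$(i)$ The measure $\sigma'=\sigma\wedge\sigma_{S}$ is nonzero and symmetric. It is mixing because $\sigma'\ll\sigma$. By Lemma \ref{factor}, $G_{\sigma'}$ is a factor of $S$. So $(\sigma')^{*k}\ll\sigma_{S}$ for all $k$. For $k\alpha>1$ we also have $(\sigma')^{*k}\ll\sigma^{*k}\ll\lambda$.

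$(ii)$ Let $(t_{j})_{j\geq1}$ be dense in $\T$, with $t_{1}=0$. The measure $\sum_{j}2^{-j-1}\sigma*(\delta_{t_{j}}+\delta_{-t_{j}})$ is symmetric and singular, and it has the required support and decay. It dominates $\sigma/2$, so $(i)$ applies.
\end{proof}

\section{A Mixing Masa Determined by Its Bimodule}

Let $S$ be an ergodic automorphism of a non--atomic space $(X,\mu)$. Write $A_{S}$ for the masa $L(\Z)\cong L^{\infty}(\T,\lambda)$ in the hyperfinite $\mathrm{II}_{1}$ factor $L^{\infty}(X,\mu)\rtimes_{S}\Z$. The bimodule $L^{2}(L^{\infty}(X,\mu)\rtimes_{S}\Z)\ominus L^{2}(A_{S})$ is described by a measure class on $\T\times\T$, the left--right measure, together with a multiplicity function. By \cite[Theorem 5.3]{CFM} and its proof (see also \cite{NS}), the left--right measure is the class of
\[
\eta_{S}=\int_{\T}\delta_{t}\otimes(\sigma_{S}*\delta_{t})\,d\lambda(t),
\]
and the multiplicity at $(t,t+\xi)$ is the spectral multiplicity of $S$ at $\xi$.

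Two such masas have the same \emph{measure--multiplicity invariant} if there is an automorphism $F$ of $(\T,\lambda)$ such that $F\times F$ identifies their left--right measures and their multiplicity functions \cite[Definition 2.1]{CFM}. Conjugate masas have the same invariant. The map $F$ is only assumed measurable, so this is a priori weaker than spectral isomorphism.

\begin{Theorem}\label{masa}
Let $T=G_{\sigma}$, with $\sigma$ as in Theorem \ref{construction}$(ii)$. Then $A_{T}$ is a mixing masa with Puk\'anszky invariant $\{1\}$. If $A_{S}$ has the same measure--multiplicity invariant as $A_{T}$, then $S$ is isomorphic to $T$. In particular, $A_{S}$ and $A_{T}$ are conjugate.
\end{Theorem}

\begin{proof}
Since $T$ is mixing, so is $A_{T}$ \cite{JS}. Its multiplicity function is $1$ because $T$ has simple spectrum. Let $F$ carry the invariant of $A_{S}$ to that of $A_{T}$. Then $S$ has simple spectrum. By Theorem \ref{mainB}, it suffices to prove that $\sigma_{S}\sim\sigma_{T}$.

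Put $d(t,\xi)=F(t+\xi)-F(t)$. Disintegrate $(F\times F)_{*}\eta_{S}$ and $\eta_{T}$ over the first coordinate. We find that
\begin{equation}\label{fibres}
d(t,\cdot)_{*}\sigma_{S}\sim\sigma_{T}\qquad\text{for almost every }t.
\end{equation}
In particular, $\sigma_{S}$ is non--atomic.

The measure $\sigma_{T}$ is carried by the free abelian group generated by $K^{+}$. Each element of this group has a finite support in the basis $K^{+}$. The set of pairs of elements whose supports meet is $\sigma$--compact. It is null for every $\sigma^{*k}\otimes\sigma^{*l}$, because $\sigma$ is non--atomic. So it is null for $\sigma_{T}\otimes\sigma_{T}$.

Let $(t,\xi,\zeta)$ have law $\lambda\otimes\sigma_{S}\otimes\sigma_{S}$. The increments of $F$ along the sides of the parallelogram with vertices $t$, $t+\xi$, $t+\zeta$, $t+\xi+\zeta$ are
\[
y_{1}=d(t,\xi),\quad y_{2}=d(t+\xi,\zeta),\quad y_{3}=d(t,\zeta),\quad y_{4}=d(t+\zeta,\xi).
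\]
They satisfy $y_{1}-y_{4}=y_{3}-y_{2}$. Each vertex, together with the two steps leaving it, again has law $\lambda\otimes\sigma_{S}\otimes\sigma_{S}$. By \eqref{fibres}, the increments along adjacent sides almost surely have disjoint supports. So the supports of $y_{1}$ and $y_{4}$ are disjoint from those of $y_{2}$ and $y_{3}$, which forces $y_{1}=y_{4}$.

As $\sigma_{S}$ is non--atomic, we can fix irrational $\xi$ and $\zeta$ with $d(t+\zeta,\xi)=d(t,\xi)$ for almost every $t$. Then $d(\cdot,\xi)$ is constant almost everywhere. Hence $e\circ F$ is an eigenfunction of the rotation by $\xi$, and so $F(t)=qt+t_{0}$ almost everywhere for some $q\in\Z$. Since $F$ is invertible, $q=\pm1$. Now \eqref{fibres} and the symmetry of $\sigma_{S}$ give $\sigma_{S}\sim\sigma_{T}$.
\end{proof}

\appendix
\section{A Probabilistic Lemma}

We prove that sparse random sets are scattered. The argument for (S2) follows Erd\H{o}s and R\'enyi \cite{ER}.

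\begin{Lemma}\label{random}
Let $0<\eta<1$, $k=\lceil9/\eta\rceil$ and $g(\eta)=32k+4$. Let $Q,R,D$ be powers of two. Let $B_{1},\ldots,B_{N}\subset[1/8,3/8]$ be distinct dyadic intervals of length $R/Q$, where $N\geq1$ and
\begin{equation}\label{hyp}
16DN\leq RQ^{-2\eta}.
\end{equation}
Choose $a_{1},\ldots,a_{N}$ independently, with $a_{j}$ uniform among the midpoints of the $R$ dyadic subintervals of $B_{j}$ of length $1/Q$. If $Q$ is large enough in terms of $\eta$, then with probability at least $3/4$ the set $\Gamma=\{\pm a_{j}\}$ is $g(\eta)$--scattered at scale $L=Q/D$.
\end{Lemma}

\begin{proof}
Note that $L\geq16$ and $N\leq Q/4$. The points $a_{j}$ lie in the symmetric grid $\mathcal{G}=Q^{-1}(\Z+\frac12)\subset\T$, and their ranges are disjoint. So
\begin{equation}\label{hit}
\sum_{j}\Prob(a_{j}\in A)\leq\abs{A}/R\qquad\text{for every }A\subset\mathcal{G}.
\end{equation}
An open arc of length $2/L$ contains at most $2D$ points of $\mathcal{G}$.

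\emph{Condition} (S1). It can fail only if $\abs{a_{j}-a_{l}}<1/L$ for some $j\neq l$. Conditioning on $a_{j}$ and using \eqref{hit}, we see that this has probability at most $2DN/R\leq Q^{-2\eta}$.

\emph{Condition} (S2). Every open arc of length $2/L$ lies in one of the $L$ arcs $Y=[r/L,(r+3)/L]$. Fix such a $Y$. For $j\neq l$, let $\Omega_{jl}$ be the event that one of the four sums $\pm a_{j}\pm a_{l}$ lies in $Y$. Given $a_{j}$, this restricts $a_{l}$ to a set of at most $4(3D+1)\leq16D$ grid points, which does not depend on $l$. By \eqref{hit} and \eqref{hyp},
\[
\sum_{j\neq l}\Prob(\Omega_{jl})\leq16DN/R\leq Q^{-2\eta}.
\]
Events attached to disjoint pairs of indices are independent. So the probability that, for some $Y$, the events occur for $k$ disjoint pairs is at most $LQ^{-2\eta k}\leq Q^{-17}$.

Suppose that this does not happen and that (S1) holds. For each $Y$, a maximal disjoint family of occurring pairs involves fewer than $2k$ indices, that is, fewer than $4k$ points of $\Gamma$. If $a+b\in Y$ and $b\neq\pm a$, then $a$ or $b$ is one of these points, and by (S1) the other has at most $4$ possible values. This accounts for at most $32k$ pairs $(a,b)$. By (S1) again, at most $4$ points $a\in\Gamma$ satisfy $2a\in Y$. Hence (S2) holds.

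\emph{Condition} (S3). For $m\geq2N$ take $E=\Gamma$. Let $1\leq m<2N$. Consider the data consisting of a set $J\subset\{1,\ldots,N\}$ with $\abs{J}\leq m$, and numbers $z_{j}\in Q^{-2}(\Z+i\Z)$ with $\abs{z_{j}}\leq2Q$ for $j\in J$. For large $Q$ there are at most $Q^{8m}$ such data. Fix one, and put
\[
\psi=\exp\Big(i\sum_{j\in J}(z_{j}e_{a_{j}}+\overline{z_{j}}e_{-a_{j}})\Big),\qquad \tau^{2}=\frac{Q^{-\eta}}{N}.
\]
Let $A$ be the set of $y\in\mathcal{G}$ with $|\widehat{\psi}(y)|>\tau$ or $|\widehat{\psi}(-y)|>\tau$. It depends only on $(a_{j})_{j\in J}$. Lemma \ref{bessel}, applied to $\mathcal{G}$, gives $\abs{A}\leq4D\tau^{-2}$.

Condition on $(a_{j})_{j\in J}$. The events $a_{j}\in A$, $j\notin J$, are then independent. By \eqref{hit} and \eqref{hyp}, their probabilities sum to at most $4DNQ^{\eta}/R\leq Q^{-\eta}$. So the probability that at least $km$ of them occur is at most $Q^{-\eta km}\leq Q^{-9m}$. Summing over all data and all $m$, we conclude that outside an event of probability at most $2/Q$, fewer than $km$ of them occur for every $m$ and every choice of data.

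Assume this and (S1). Let $c$ be Hermitian with $\abs{\supp c}\leq m$ and $\norm{c}\leq m$. Round its entries to obtain data $(J,z)$ as above, whose function $\psi$ satisfies
\[
\norm{e^{iP_{c}}-\psi}\leq\sqrt{m}\,Q^{-2}\leq Q^{-1}.
\]
Let $E$ consist of the points $\pm a_{j}$ such that $j\in J$ or $a_{j}\in A$. Then $\abs{E}\leq2(k+1)m\leq g(\eta)m$. For large $Q$,
\[
\norm{1_{\Gamma\setminus E}\F e^{iP_{c}}}^{2}\leq\big(\sqrt{2N}\,\tau+Q^{-1}\big)^{2}\leq Q^{-\eta/2}\leq m^{-1/g(\eta)},
\]
since $m\leq Q$ and $g(\eta)\geq2/\eta$. This is (S3).

The total probability of failure is at most $Q^{-2\eta}+Q^{-17}+2/Q$, which is less than $1/4$ for large $Q$.
\end{proof}

\end{document}
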